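\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\eps{{\varepsilon}}
\newcommand\tr{\operatorname{trace}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\bq{{\mathbf{q}}}
\newcommand\bz{{\mathbf{z}}}
\newcommand\HS{{\mathrm{HS}}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Bulk universality via a Riccati identity]{Bulk universality for
Hermitian Wigner matrices via a Riccati identity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H$ be an $n\times n$ Hermitian Wigner matrix whose entries have
subexponential decay. Erd\H{o}s, Ram\'irez, Schlein, Tao, Vu and Yau proved
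that its averaged correlation functions and its gap distribution in the bulk
have the same limits as for GUE. We give a short proof of this theorem.
If $v$ is an independent Gaussian vector, two integrations by parts produce a
closed identity for the law of $v^*(H-w)^{-1}v$. Read as an evolution in the
spectral scale, this identity is the Fokker--Planck equation of a random
M\"obius map, which contracts the upper half-plane to a point. The limit
therefore cannot depend on the entries. We use no Dyson Brownian motion, no
formula for Gaussian divisible matrices and no moment matching, and the one
resolvent bound that is needed is proved here.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the local behaviour of the eigenvalues of a large
Hermitian Wigner matrix in the interior of its spectrum. We begin with the
model.

\begin{definition}[Wigner matrices]\label{def:wigner}
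Let $x,\tilde x$ be centred real random variables with variances $1/2$ and $1$.
Assume that for some constants $C,C'$ both $\P(|x|\ge t^C)$ and
$\P(|\tilde x|\ge t^C)$ are at most $e^{-t}$ when $t\ge C'$. A \emph{Wigner
matrix} is a Hermitian $n\times n$ matrix $H=(h_{ab})$ with
$$
h_{ab}=n^{-1/2}(x_{ab}+iy_{ab})\quad(a<b),\qquad h_{aa}=n^{-1/2}x_{aa},
$$
where $x_{ab},y_{ab}$ are copies of $x$, the $x_{aa}$ are copies of
$\tilde x$, and all these variables are independent.
\end{definition}

Gaussian $x,\tilde x$ give the Gaussian unitary ensemble (GUE). Write
$\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of $H$, and $p_n^{(k)}$ for
the joint density of $k$ of them, drawn uniformly without replacement. (It is
read as a measure if there is no density.) The semicircle density and the sine
kernel are
$$
\rho_{sc}(u)=\frac1{2\pi}\sqrt{(4-u^2)_+},\qquad
K(\alpha,\alpha')=\frac{\sin\pi(\alpha-\alpha')}{\pi(\alpha-\alpha')}.
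$$
We shall prove the following two theorems of Erd\H{o}s, Ram\'irez, Schlein,
Tao, Vu and Yau \cite{ERSTVY}.

\begin{theorem}[Averaged correlation functions]\label{main1}
Let $H$ be a Wigner matrix, let $\eps>0$ and $[u-\eps,u+\eps]\subset(-2,2)$,
and let $f\in C_c(\R^k)$ with $k\ge1$. Then, as $n\to\infty$,
$$
\frac1{2\eps}\int_{u-\eps}^{u+\eps}\int_{\R^k}
\frac{f(\alpha)}{\rho_{sc}(u')^k}\,
p_n^{(k)}\Big(u'+\frac{\alpha_1}{n\rho_{sc}(u')},\dots,
u'+\frac{\alpha_k}{n\rho_{sc}(u')}\Big)\,d\alpha\,du'
$$
tends to $\int_{\R^k}f(\alpha)\det(K(\alpha_j,\alpha_l))_{j,l=1}^k\,d\alpha$.
\end{theorem}

\begin{theorem}[Averaged gap distribution]\label{main2}
Let $H$ be a Wigner matrix, let $|u|<2$ and $s>0$, and put
$$
\Lambda_n(u,s,\eps)=\frac1{2\eps n\rho_{sc}(u)}\,
\#\Big\{j<n:\ |\lambda_j-u|\le\eps,\
\lambda_{j+1}-\lambda_j\le\frac{s}{n\rho_{sc}(u)}\Big\}.
$$
If $\mathcal K_\alpha$ denotes the operator with kernel $K$ on
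$L^2((0,\alpha))$, then
$$
\lim_{\eps\to0}\lim_{n\to\infty}\E\,\Lambda_n(u,s,\eps)
=\int_0^s\frac{d^2}{d\alpha^2}\det(1-\mathcal K_\alpha)\,d\alpha.
$$
\end{theorem}

Let us review the known proofs. The GUE case is classical \cite{Meh}.
Johansson \cite{Joh} treated matrices with a Gaussian component of fixed size,
by an explicit contour integral. In \cite{EPRSY} this component was allowed to
be small, with the help of the local semicircle law, and \cite{ERSTVY} removed
it by a variant of the four moment theorem of Tao and Vu \cite{TV}. Later
proofs keep these three steps but change the middle one, using the relaxation
of Dyson Brownian motion \cite{ESY2,EYbook} or, recently, an explicit kernel
for the addition of Gaussian rows and columns \cite{Him}.

The work closest to ours is that of Bourgade and Huang \cite{BH}. They show
that the loop equations for the Stieltjes transform characterize the
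$\mathrm{Sine}_\beta$ process for rational $\beta$, so that universality
follows from a local law and integration by parts. The difficulty then lies
in the characterization. Its proof derives sub-Gaussian concentration, passes
to expected ratios of characteristic polynomials, and classifies the solutions
of the deformed Calogero--Moser--Sutherland systems that these satisfy.

We take from \cite{BH} the plan of determining the limit from an approximate
integration by parts identity, but we change the observable. In place of the
trace of the resolvent we use its quadratic form in an independent Gaussian
vector, suitably rescaled to a function $q(z)$. Integrating by parts once in
the matrix and once in the vector, we find that the trace cancels, and a closed
identity of Riccati type remains (Proposition \ref{prop:riccati}). It implies
that the law of $q(z)$ is obtained from that of $q(e^{-r}z)$ by applying a
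random M\"obius map $T_r$ which does not depend on $H$. For large $r$ this map
sends the whole upper half-plane into a small disc (Proposition
\ref{prop:weyl}). Nothing therefore needs to be known about $q(e^{-r}z)$, and
no equation has to be solved.

Several ingredients are borrowed. Up to normalization, $T_r$ is the transfer
matrix of the $\mathrm{Sine}_2$ operator of Valk\'o and Vir\'ag \cite{VV2},
which grew out of the diffusions in \cite{KS,VV1}. That its spectral measure
has independent exponential weights \cite{VV3} (see also \cite{NV}) explains
why $q$ is the right observable. The contraction is Weyl's limit point
argument \cite{Weyl,Rem}. Approximate integration by parts in the entries goes
back to \cite{KKP}, the deduction of moment bounds from loop equations appears
in \cite{BMP,BH}, and Proposition \ref{prop:tame} is a crude form of the
bootstrap behind the local semicircle law \cite{ESY1}. What appears to be new
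is the identity for $q$ and its use to connect a Wigner matrix directly to
$T_r$.

Apart from textbook linear algebra and probability, we quote three facts. Let
$\Xi$ be the \emph{sine process}, the stationary simple point process with
correlation functions $\det(K(\alpha_j,\alpha_l))$, and let
$\|\cdot\|_p$ denote the $L^p(\P)$ norm.
\begin{itemize}
\item[(a)] If $X\in\C^n$ has independent centred entries of variance $1$, whose
moments of each order are uniformly bounded, then
$\|X^*AX-\tr A\|_p\le C_p\|A\|_\HS$ for deterministic $A$ and $p<\infty$
\cite[Lemma B.26]{BS}.
\item[(b)] For GUE and $|u|<2$, the points $n\rho_{sc}(u)(\lambda_\ell-u)$
converge in distribution to $\Xi$. Also,
$\P(\Xi\cap(0,\alpha)=\emptyset)=\det(1-\mathcal K_\alpha)$, a smooth function
of $\alpha$ \cite{Meh,Dei}.
\item[(c)] $\Xi$ is mixing under translations \cite[Theorem 7]{Sos}.
\end{itemize}

\section{Proof of theorems}

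Throughout, $n$ is large, $u$ lies in a compact subset of $(-2,2)$, and the
parameters $z,z_j$ lie in compact subsets of $\C\setminus\R$. All estimates are
uniform on such sets. Put $\rho=\rho_{sc}(u)$ and $\sigma=\pi\rho$, so that
$\sigma^2=1-u^2/4$. Let $v\in\C^n$ be independent of $H$, with $\sqrt n\,v$ a
standard complex Gaussian vector, and set
$$
G(w)=(H-w)^{-1},\qquad m(w)=\tfrac1n\tr G(w),\qquad Q(w)=v^*G(w)v.
$$
Let $\psi_\ell$ be orthonormal eigenvectors of $H$. The point process of
interest is $\xi_n=\sum_\ell\delta_{\alpha_\ell}$, where
$\alpha_\ell=n\rho(\lambda_\ell-u)$, and our observable is
\begin{equation}\label{qdef}
q(z):=\frac1\sigma\Big(Q\Big(u+\frac z{n\rho}\Big)+\frac u2\Big)
=\frac u{2\sigma}+\frac1\pi\sum_\ell\frac{\gamma_\ell}{\alpha_\ell-z},
\qquad\gamma_\ell=n|\psi_\ell^*v|^2.
\end{equation}
Given $H$, the $\gamma_\ell$ are independent exponential variables of mean $1$.
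The function $q$ maps the upper half-plane $\C_+$ to itself, and
$|q'(z)|\le\Im q(z)/\Im z$.

We first need a rough bound on the resolvent. Call a random variable $Y$
\emph{tame} if $\|Y\|_p\le C_{p,\delta}\,n^\delta$ for all $p<\infty$ and
$\delta>0$. Polynomials in tame variables are tame.

\begin{proposition}\label{prop:tame}
Let $G=G(u+z/(n\rho))$. Then $G_{ab}$, $(Gv)_a$, $(v^*G)_a$ and $v^*Gv$ are
tame, uniformly in $a,b$. This remains true, uniformly, if one entry of $H$ and
its mirror image are multiplied by a constant $\theta\in[0,1]$.
\end{proposition}

\begin{proof}
Fix $0<\delta<1$. Consider first $w=u+i\eta$, where $\eta$ is a power of $2$ in
$[n^{-1+\delta},1]$, and put $\zeta=w+m(w)$. Let $G^{(a)}$ be the resolvent of
$H$ with row and column $a$ deleted, and let $h$ be column $a$ without its
diagonal entry. Schur's formula reads
$$
-1/G_{aa}(w)=\zeta+Z_a,\qquad Z_a=h^*G^{(a)}h-m-h_{aa}.
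$$
Interlacing gives $|\tr G^{(a)}-nm|\le C/\eta$, and hence
$$
\frac1{n^2}\|G^{(a)}\|_\HS^2=\frac{\Im\tr G^{(a)}}{n^2\eta}
\le\frac{|\zeta|}{n\eta}+\frac C{(n\eta)^2}.
$$
Apply (a) to $h$, conditionally on $G^{(a)}$, and then Markov's inequality. (A
factor $\theta$ is absorbed into the matrix $A$, and moves the conditional mean
by at most $1/(n\eta)$.) Outside an event of probability $O(n^{-D})$, for any
$D$, we obtain $|Z_a|\le n^{-\delta/4}(1+|\zeta|)$ for all $a$ and $\eta$. We
work outside this event.

Suppose that $|\zeta|\ge1/8$ for some $\eta$. Then $G_{aa}=-(1+o(1))/\zeta$
uniformly in $a$, and averaging over $a$ gives $\zeta-w=-(1+o(1))/\zeta$. Since
$|w|<3$, this forces $|\zeta|\ge1/4$, and so $|G_{aa}|\le5$. On the other hand
$|d\zeta/dw|\le\Im\zeta/\eta\le|\zeta|/\eta$, so halving $\eta$ at worst halves
$|\zeta|$. As $|\zeta|\ge1$ at $\eta=1$, induction shows that
$|G_{aa}(u+i\eta)|\le5$ for all our $\eta$.

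Now take $w=u+z/(n\rho)$. For real $\lambda$ we have
$|\lambda-w|\ge c(|\lambda-u|+1/n)$, whence
$$
\frac1{|\lambda-w|}\le C+Cn^\delta\sum_\eta\frac{\eta}{(\lambda-u)^2+\eta^2}.
$$
Thus $\sum_\ell|\psi_\ell(a)|^2/|\lambda_\ell-w|\le Cn^\delta\log n$, and the
Cauchy--Schwarz inequality gives the same bound for $|G_{ab}|$. On the
exceptional event we use $\|G\|\le Cn$. This shows that $G_{ab}$ is tame.
Given $H$, the variables $(Gv)_a$ and $(v^*G)_a$ are centred Gaussians of
variance $\Im G_{aa}/(n\Im w)\le C|G_{aa}|$, so they are tame. Finally $v^*Gv$
is tame by (a), because $n^{-2}\|G\|_\HS^2\le C|m|$.
\end{proof}

We come to the main identity. For distinct $z_1,\dots,z_k\in\C_+$ write
$\bq(\bz)=(q(z_1),\dots,q(z_k))$. Put $z_{-j}=\bar z_j$, $q_j=q(z_j)$ and
$q_j'=q'(z_j)$, so that $q_{-j}=\bar q_j$. From now on the indices $j,l$ run
over $\pm1,\dots,\pm k$, and $\partial_j=\partial/\partial q_j$ is the
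Wirtinger derivative.

\begin{proposition}[Riccati identity]\label{prop:riccati}
Fix $p\ge0$. Let $\Phi$ be a smooth function on $\C^k$ whose derivatives of
orders $0$ to $3$ are bounded by $(1+|\bq|)^p$. Then for every $j$, with
$\Phi$ evaluated at $\bq(\bz)$,
\begin{equation}\label{riccati}
\E\big[\big(\pi(1+q_j^2)-q_j'\big)\Phi\big]
=\sum_{l\ne j}\E\Big[\frac{(q_j-q_l)^2}{z_j-z_l}\,\partial_l\Phi\Big]
+O(n^{-1/4}).
\end{equation}
\end{proposition}

\begin{proof}
Let $w_l=u+z_l/(n\rho)$, $G_l=G(w_l)$, $Q_l=Q(w_l)$ and
$\Phi_l=\partial\Phi/\partial Q_l=\sigma^{-1}\partial_l\Phi$. We write
$w,G,Q,m$ for the values at $w_j$. Apply the Gaussian rule
$\E[\bar v_aY]=\frac1n\E[\partial Y/\partial v_a]$ to
$Q^2\Phi=\sum_a\bar v_a(Gv)_aQ\Phi$. Since
$\partial Q_l/\partial v_a=(v^*G_l)_a$, this gives
\begin{equation}\label{ibpv}
\E[Q^2\Phi]=\E\Big[mQ\Phi+\frac1nQ'\Phi
+\frac1n\sum_lQ\,(v^*G_lGv)\,\Phi_l\Big],\qquad Q'=v^*G^2v.
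\end{equation}

Next, $|v|^2+wQ=v^*HGv=\sum_{a,b}h_{ab}\bar v_a(Gv)_b$. By the same rule,
$\E[(|v|^2+wQ)\Phi]=\sum_{a,b}\E[h_{ab}F_{ab}]$, where
$$
F_{ab}=\frac1n\frac{\partial}{\partial v_a}\big[(Gv)_b\Phi\big]
=\frac1n\Big(G_{ba}\Phi+(Gv)_b\sum_l(v^*G_l)_a\Phi_l\Big).
$$
Regard $F_{ab}$ as a function of the single entry $h_{ab}=\bar h_{ba}$. Expand
$F_{ab}$ to first order and $\partial F_{ab}/\partial h_{ba}$ to zeroth order
about $h_{ab}=0$, with integral remainders. We have $\E h_{ab}=0$,
$\E|h_{ab}|^2=1/n$, and $\E h_{ab}^2=0$ for $a\ne b$. So the main terms in the
following difference cancel, and the Cauchy--Schwarz inequality leaves
$$
\Big|\E[h_{ab}F_{ab}]-\frac1n\E\frac{\partial F_{ab}}{\partial h_{ba}}\Big|
\le Cn^{-3/2}\sup_{0\le\theta\le1}\|\nabla^2F_{ab}(\theta h_{ab})\|_2.
$$
As $\partial G/\partial h_{ba}=-Ge_be_a^*G$, the second derivatives of
$nF_{ab}$ are polynomials in the variables of Proposition \ref{prop:tame} and
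in derivatives of $\Phi$ of order at most $3$. They are therefore tame, and the
$n^2$ errors add up to $O(n^{-1/2+\delta})$. Using the Gaussian rule backwards,
we find that up to $O(n^{-1/4})$
\begin{equation}\label{ibph}
\begin{split}
\E[(|v|^2+wQ)\Phi]
&=\frac1n\sum_{a,b}\E\Big[\bar v_a
\frac{\partial}{\partial h_{ba}}\big[(Gv)_b\Phi\big]\Big]\\
&=-\E\Big[mQ\Phi+\frac1n\sum_lQ_l\,(v^*G_lGv)\,\Phi_l\Big].
\end{split}
\end{equation}

Add \eqref{ibpv} and \eqref{ibph}. The terms with $m$ cancel, as do those with
$l=j$. For $l\ne j$ we have $v^*G_lGv=(Q-Q_l)/(w-w_l)$. Since
$\||v|^2-1\|_2=n^{-1/2}$ and $w-u=O(1/n)$, we arrive at
$$
\E\Big[\Big(1+uQ+Q^2-\frac{Q'}n\Big)\Phi\Big]
=\frac1n\sum_{l\ne j}\E\Big[\frac{(Q-Q_l)^2}{w-w_l}\,\Phi_l\Big]+O(n^{-1/4}).
$$
Here $1+uQ+Q^2=\sigma^2(1+q_j^2)$ and $Q'/n=\sigma^2q_j'/\pi$. Multiplication
by $\pi/\sigma^2$ yields \eqref{riccati}.
\end{proof}

The identity bounds moments at once. Take $k=1$ and $\Phi=q^{p-2}\bar q^{\,p}$
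with an integer $p\ge2$. Since $|q'|\le C|q|$, \eqref{riccati} gives
$\E|q|^{2p}\le C(1+\E|q|^{2p-1})$, so $\E|q|^{2p}$ is bounded. By \eqref{qdef},
$\xi_n(I)\le C_I\,\E[\Im q(i)\mid H]$ for every bounded interval $I$. Hence
\begin{equation}\label{moments}
\|q(z)\|_p=O(1),\qquad\|\xi_n(I)\|_p=O(1)\qquad\text{for all }p<\infty.
\end{equation}

We now turn \eqref{riccati} into an evolution equation. Let $f$ be a smooth
function on $\widehat\C^k$, where $\widehat\C$ is the Riemann sphere, and write
$\approx$ for equality up to $O(n^{-1/4}\|f\|_{C^5})$. The vector fields
$\partial_j$, $q_j\partial_j$, $q_j^2\partial_j$ are smooth on $\widehat\C^k$.
Apply \eqref{riccati} to $\Phi=\partial_jf$, multiply by constants $c_j$, sum
over $j$ and symmetrize:
\begin{equation}\label{summed}
\E\sum_jc_jq_j'\,\partial_jf\approx
\E\Big[\pi\sum_jc_j(1+q_j^2)\partial_jf
-\frac12\sum_{j\ne l}\frac{c_j-c_l}{z_j-z_l}(q_j-q_l)^2\partial_j\partial_lf\Big].
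\end{equation}
We use this for translations and for dilations of $\bz$.

With $c_j=1$ and $\mathcal R=\sum_j(1+q_j^2)\partial_j$, it says that for real
$t$
\begin{equation}\label{translate}
\frac d{dt}\E f(\bq(\bz+t))\approx\pi\,\E(\mathcal Rf)(\bq(\bz+t)).
\end{equation}
The flow of $\pi\mathcal R$ acts on each coordinate by
$R_tq=(q\cos\pi t+\sin\pi t)/(\cos\pi t-q\sin\pi t)$, and $R_1$ is the
identity. By \eqref{translate},
$\frac d{dt}\E(f\circ R_{-t})(\bq(\bz+t))\approx0$. Let $U$ be uniform on
$[0,1]$ and independent of $H,v$. Integrating first the last relation and then
\eqref{translate} over $[0,1]$, we get
\begin{equation}\label{period}
\E f(\bq(\bz+1))\approx\E f(\bq(\bz)),\qquad
\E(\mathcal Rf)(\bq(\bz+U))\approx0.
\end{equation}

Next use \eqref{summed} at the points $e^{-r}z_j+U$, with $c_j=e^{-r}z_j$ and
$r$ in a bounded interval. All the difference quotients equal $1$, and
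$$
-\frac12\sum_{j,l}(q_j-q_l)^2\partial_j\partial_lf
=\sum_{j,l}(1+q_jq_l)\partial_j\partial_lf-\mathcal R\sum_l\partial_lf.
$$
The last term has negligible expectation by \eqref{period}, whose proof used
only four derivatives of the test function. We conclude that
\begin{equation}\label{fp}
\frac d{dr}\E f(\bq(e^{-r}\bz+U))\approx-\E(\mathcal A_rf)(\bq(e^{-r}\bz+U)),
\end{equation}
where
$$
\mathcal A_r=\pi e^{-r}\sum_jz_j(1+q_j^2)\partial_j
+\sum_{j,l}(1+q_jq_l)\partial_j\partial_l.
$$

The operator $\mathcal A_r$ generates a random M\"obius map. Let $M,N$ be
independent real Brownian motions with variance $2r$ at time $r$. Define
$2\times2$ matrices $T_r=T_r(z)$ by $T_0=I$ and the linear It\^o equation
\begin{equation}\label{sde}
dT=T\begin{pmatrix}dM&dN\\0&0\end{pmatrix}+\pi ze^{-r}\,TJ\,dr,
\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
Matrices act on $\widehat\C$ by fractional linear transformations.

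\begin{proposition}\label{prop:weyl}
For $z\in\C_+$, the spherical diameter of $T_r(z)\C_+$ tends to $0$ almost
surely as $r\to\infty$.
\end{proposition}

\begin{proof}
The matrix $A_r=T_r(0)$ is real and upper triangular, with diagonal entries
$e^{M_r-r}$ and $1$, so it maps $\C_+$ onto itself. Write $T_r(z)=W_rA_r$.
Since $JA^{-1}=A^{\mathsf T}J/\det A$, the matrix $W$ solves the ordinary
differential equation
$$
\dot W=zWBJ,\qquad W_0=I,\qquad B_r=\pi e^{-M_r}A_rA_r^{\mathsf T}>0.
$$
In particular $\det W=1$. Moreover $\tr B_r\ge\pi e^{-M_r}$, so
$\int_0^\infty\tr B=\infty$ almost surely, by the recurrence of $M$.
Differentiating $WJW^*$ shows that
$$
iW_rJW_r^*=iJ+S_r,\qquad S_r:=2\Im z\int_0^rWBW^*\ge0.
$$

We claim that $\tr S_r\to\infty$. If not, $\|WB^{1/2}\|_\HS^2$ is integrable on
$[0,\infty)$. Because $W^{\mathsf T}JW=J$, the equation can be written as
$\dot W=z(WBW^{\mathsf T})JW$, and its coefficient is then integrable. By
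Gronwall's inequality $W$ is bounded, and so is $W^{-1}$. But then
$\tr B\le\|W^{-1}\|^2\|WB^{1/2}\|_\HS^2$ is integrable, a contradiction.

Given $q\in\C_+$, let $\omega$ be a unit row vector annihilating
$W_r(q,1)^{\mathsf T}$. Then $\omega W_r=c\,(1,-q)$ for some scalar $c$, and
$\omega(iJ+S_r)\omega^*=-2|c|^2\Im q<0$. Thus $\omega S_r\omega^*\le1$. If $e$
is a unit top eigenvector of $S_r$, it follows that $|\omega e|^2\le2/\tr S_r$.
Now $|\omega e|$ is the chordal distance between $W_rq$ and the point of
$\widehat\C$ represented by $e$, which does not depend on $q$.
\end{proof}

For deterministic $\bq\in\widehat\C^k$ put
$$
\phi_r(\bq)=\E f\big(T_r(z_1)q_1,\dots,T_r(z_k)q_k\big).
$$
As \eqref{sde} is linear and $\det T_r=e^{M_r-r}$, all moments of $T_r^{\pm1}$
are locally bounded in $r$. So $\phi_r$ is smooth, with $\|\phi_r\|_{C^5}$
locally bounded. The increment in \eqref{sde} multiplies $T$ on the right, and
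moves $q$ to $q+q\,dM+dN+\pi ze^{-r}(1+q^2)\,dr$. It\^o's formula therefore
gives $\partial_r\phi_r=\mathcal A_r\phi_r$. Together with \eqref{fp}, this
shows that $\E\phi_r(\bq(e^{-r}\bz+U))$ has derivative $O(n^{-1/4})$ on every
bounded interval of $r$. Hence, for each fixed $r$,
\begin{equation}\label{duality}
\E f(\bq(\bz+U))=\E\phi_r(\bq(e^{-r}\bz+U))+o(1)\qquad(n\to\infty).
\end{equation}
The function $\phi_r$ does not depend on $H$, and by Proposition
\ref{prop:weyl} its oscillation on $\C_+^k$ tends to $0$ as $r\to\infty$.
Letting $n\to\infty$ and then $r\to\infty$, we obtain
\begin{equation}\label{universal}
\lim_{n\to\infty}\E f(\bq(\bz+U))=\lim_{r\to\infty}\phi_r(i,\dots,i).
\end{equation}
The right side is the same for every Wigner matrix. It remains to translate
this into a statement about eigenvalues.

\begin{proposition}\label{prop:sine}
For each $u\in(-2,2)$, $\xi_n$ converges to $\Xi$ in distribution, for the
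vague topology.
\end{proposition}

\begin{proof}
Let $\tau_t$ shift a configuration by $-t$. For $0\le g\in C_c(\R)$ put
$\Psi(\xi)=\exp(-\int g\,d\xi)$ and $\tilde g=e^g-1$. Since the $\gamma_\ell$
are exponential,
$$
\E\Psi(\tau_t\xi_n)=\E\exp\Big(-\sum_\ell\gamma_\ell\,\tilde g(\alpha_\ell-t)\Big).
$$
Let $P_z(\alpha)=\frac1\pi\Im\frac1{\alpha-z}$ be the Poisson kernel, and let
$\delta>0$. A Riemann sum for the Poisson integral of $\tilde g$ at a small
height provides distinct $z_1,\dots,z_k\in\C_+$ and real $b_1,\dots,b_k$ with
$|\tilde g-\sum_{j>0}b_jP_{z_j}|\le\delta P_i$ on $\R$. By \eqref{qdef},
$$
\Big|\sum_\ell\gamma_\ell\,\tilde g(\alpha_\ell-t)
-\sum_{j>0}b_j\Im q(z_j+t)\Big|\le\delta\Im q(i+t).
$$
Approximate $\exp(-(\sum_{j>0}b_j\Im q_j)_+)$ on a large ball by some
$f\in C_c^\infty(\C^k)$ with $0\le f\le1$. By \eqref{moments}, we can arrange
that
$$
|\E\Psi(\tau_t\xi_n)-\E f(\bq(\bz+t))|\le C\delta\qquad(0\le t\le1)
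$$
for all large $n$, both for $H$ and for GUE, with $C$ independent of $\delta$.
So \eqref{period} gives $\E\Psi(\tau_1\xi_n)-\E\Psi(\xi_n)\to0$. Likewise
\eqref{universal} shows that $\E\Psi(\tau_U\xi_n)$ has the same limit as for
GUE. By (b) and stationarity, that limit is $\mu:=\E\Psi(\Xi)$.

The sequence $\xi_n$ is tight by \eqref{moments}. Let $\xi$ be a subsequential
limit, taken independent of $U$. Laplace functionals determine the law of a
point process, so $\tau_1\xi$ has the law of $\xi$ and $\tau_U\xi$ has the law
of $\Xi$. For every integer $L\ge1$, therefore,
\begin{align*}
\int_0^1|\E\Psi(\tau_t\xi)-\mu|\,dt
&=\int_0^1\Big|\E\frac1L\sum_{a=1}^L\Psi(\tau_{t+a}\xi)-\mu\Big|\,dt\\
&\le\E\Big|\frac1L\sum_{a=1}^L\Psi(\tau_a\Xi)-\mu\Big|.
\end{align*}
By (c) the right side tends to $0$ as $L\to\infty$. The integrand on the left
is continuous, so it vanishes at $t=0$. Thus $\xi$ has the law of $\Xi$.
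\end{proof}

Theorem \ref{main1} now follows. Its inner integral equals
$$
\frac{n^k}{n(n-1)\cdots(n-k+1)}\,
\E\sum_{\ell_1,\dots,\ell_k\ \mathrm{distinct}}
f(\alpha_{\ell_1},\dots,\alpha_{\ell_k}),
$$
with $\xi_n$ formed at the energy $u'$. The sum is a vaguely continuous
function of $\xi_n$, and is bounded by $\|f\|_\infty\,\xi_n(I)^k$ for a fixed
interval $I$. By Proposition \ref{prop:sine} and \eqref{moments}, the
expression converges to $\int f\det(K(\alpha_j,\alpha_l))$ for every $u'$, and
is bounded uniformly in $u'\in[u-\eps,u+\eps]$. Dominated convergence finishes
the proof. \qed

\medskip

We turn to Theorem \ref{main2}. Let $\Pi(s)$ be the expected number of points
of $\Xi$ in $[0,1)$ whose right neighbour is at distance at most $s$. This is a
probability distribution function with $\Pi(0)=0$. By stationarity and (b),
$\det(1-\mathcal K_\alpha)=\int(s-\alpha)_+\,d\Pi(s)$. Differentiating twice,
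we see that $\Pi$ is continuous and that $\Pi(s)$ is the limit asserted in the
theorem.

Take $\eps$ so small that $[u-\eps,u+\eps]\subset(-2,2)$, and let $Y_n(u')$
count the $j<n$ with $u'\le\lambda_j<u'+1/n$ and
$\lambda_{j+1}-\lambda_j\le s/(n\rho_{sc}(u))$. The count in $\Lambda_n$
differs from $n\int_{u-\eps}^{u+\eps}Y_n(u')\,du'$ by at most the number of
eigenvalues within $1/n$ of $u\pm\eps$, whose expectation is bounded by
\eqref{moments}. If $\xi_n$ is formed at the energy $u'$, then $Y_n(u')$ counts
its points in $[0,\rho_{sc}(u'))$ whose right neighbour is within
$s\rho_{sc}(u')/\rho_{sc}(u)$. This functional is at most $\xi_n([0,1])$. It is
almost surely continuous at $\Xi$, which is simple and almost surely has no
point at a prescribed place and no gap of a prescribed length. Proposition
\ref{prop:sine}, \eqref{moments} and dominated convergence give
$$
\lim_{n\to\infty}\E\,\Lambda_n(u,s,\eps)
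=\frac1{2\eps}\int_{u-\eps}^{u+\eps}\frac{\rho_{sc}(u')}{\rho_{sc}(u)}\,
\Pi\Big(\frac{s\rho_{sc}(u')}{\rho_{sc}(u)}\Big)\,du'.
$$
This tends to $\Pi(s)$ as $\eps\to0$. \qed

\section{Concluding remarks}

The proof of Theorem \ref{main1} gave convergence of the inner integral at each
energy, so the average over $u'$ can be dropped. In \cite{ERSTVY} this required
a vanishing third moment. The fixed energy statement without that hypothesis
was obtained later \cite{TV2,EY}.

Of Definition \ref{def:wigner} we used only that the entries on and above the
diagonal are independent and centred, that $\E|h_{ab}|^2=1/n$, that
$\E h_{ab}^2=0$ for $a\ne b$, and that each moment of $\sqrt n\,h_{ab}$ is
uniformly bounded. The entries need not be identically distributed, and their
real and imaginary parts need not be independent.

The existence and universality of the limit \eqref{universal} are proved
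without reference to GUE, which serves afterwards to identify the limit as the
sine process. The argument as written gives no rate of convergence, since
Proposition \ref{prop:weyl} and fact (c) were used only qualitatively. It is
also narrower in scope than \cite{BH}, which treats other values of $\beta$ and
the spectral edge.

\end{document}
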